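\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Continuous spectrum for long-range hopping]{Continuous spectrum for long-range hopping and arbitrary ergodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no ergodic potential on $\Z^d$ can localize hopping of size $|n|^{-d}$. For almost every choice of the signs of the hopping coefficients there are no eigenvalues, whatever the strength, singularities or arithmetic of the potential. The same argument gives a Gordon-type criterion for meromorphic quasiperiodic potentials in every dimension. We remove the random signs in two cases: bounded hopping of size $|n|^{-s}$, $s<d$, with i.i.d.\ potentials, and the Hilbert transform on $\Z$ with any ergodic potential. In the last case the spectrum is purely singular continuous wherever the density of states is not maximal.
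\end{abstract}

\maketitle

\section{Introduction}

This paper is about the operators
\begin{equation}\label{model}
(H_\omega u)_n=\sum_{m\in\Z^d}T(n-m)u_m+V_\omega(n)u_n
\end{equation}
on $\ell^2(\Z^d)$. The hopping $T$ is a bounded self-adjoint convolution. The potential is $V_\omega(n)=v(\tau_n\omega)$, where $\tau$ is an ergodic action of $\Z^d$ on a standard probability space and $v$ is real and measurable. No integrability of $v$ is assumed. One example is
\begin{equation}\label{qp}
V_\theta(n)=\frac{g(\theta+n\cdot\alpha)}{f(\theta+n\cdot\alpha)},\qquad\theta\in\T=\R/\Z .
\end{equation}
Here $1,\alpha_1,\dots,\alpha_d$ are rationally independent, $f,g$ are real Lipschitz functions without common zeros, and $f\ne0$ a.e. Every meromorphic potential has this form.

Write $|n|=\max_j|n_j|$. Fix a bounded self-adjoint convolution $T^0$ and numbers $c_k=c_{-k}\ge0$ with $c_0=0$, and put
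\begin{equation}\label{signs}
T_\xi(k)=T^0(k)+\xi_kc_k .
\end{equation}
The signs $\xi_k=\xi_{-k}=\pm1$ are uniformly distributed, and independent for different pairs $\pm k$. For each $\xi$ the hopping is translation invariant. We assume that $T_\xi$ is bounded for a.e.\ $\xi$. By the Salem--Zygmund inequality this holds if $c_k=O(|k|^{-s})$ with $s>d/2$. For the potentials \eqref{qp} we introduce the index
\begin{equation}\label{index}
\varkappa(\alpha)=\limsup_{|k|\to\infty}\frac{c_k}{\|k\cdot\alpha\|},
\end{equation}
where $\|\cdot\|$ is the distance to $\Z$.

The main theorem is the following.

\begin{thm}\label{main}
Let the hopping be given by \eqref{signs}.
\begin{enumerate}
\item If $\liminf_{|k|\to\infty}|k|^dc_k>0$, then for every ergodic potential, $H$ has no eigenvalues for a.e.\ $(\xi,\omega)$.
\item If the potential is \eqref{qp} and $\varkappa(\alpha)>0$, then $H$ has no eigenvalues for a.e.\ $(\xi,\theta)$.
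\end{enumerate}
\end{thm}

\noindent{\bf Remark.} Part (1) applies to the dipolar kernel on $\Z^3$ after a perturbation $\pm\eps|k|^{-3}$, for any $\eps>0$ and at any coupling. For $c_k=\eps e^{-\gamma|k|}$, part (2) excludes eigenvalues as soon as $\limsup|k|^{-1}\ln(1/\|k\cdot\alpha\|)>\gamma$. Exponential smallness of a single linear form is therefore enough in every dimension.
\smallskip

The next two theorems concern deterministic hopping. Let $\mu_n$ be the spectral measure of $\delta_n$.

\begin{thm}\label{iid}
Let $d/2<s<d$, and suppose that
\begin{equation}\label{size}
|T(n)|\le C|n|^{-s},\qquad\limsup_{N\to\infty}N^{s-d}\sum_{|n|\le N}|T(n)|>0 .
\end{equation}
Let the $V(n)$ be i.i.d.\ with an absolutely continuous law. Then almost surely, for every $\kappa<1-s/d$,
\begin{equation}\label{packing}
\liminf_{\eta\to0}\eta^{-\kappa}\mu_0([E-\eta,E+\eta])=0\quad\text{for $\mu_0$-a.e. }E .
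\end{equation}
In particular $H$ has no eigenvalues, and its spectral measures vanish on sets of packing dimension less than $1-s/d$.
\end{thm}

Bounded operators satisfying \eqref{size} include the Bochner--Riesz multipliers of order less than $(d-1)/2$ for $d\ge2$, and $T(n)=e^{in\ln|n|}|n|^{-s}$ for $d=1$.

\begin{thm}\label{hilbert}
Let $d=1$, $T(n)=1/(2\pi in)$ for $n\ne0$, and $T(0)=0$. For every ergodic potential:
\begin{enumerate}
\item almost surely $H$ has no eigenvalues;
\item the density of states measure has a density $\rho\le1$, and almost surely the spectrum of $H$ is purely singular continuous on $\{E:\rho(E)<1\}$.
\end{enumerate}
\end{thm}

The constant $1$ is optimal: for $V=0$ the spectrum is $[-\frac12,\frac12]$, it is absolutely continuous, and $\rho=1$ on it.

\begin{cor}\label{cor}
With the hopping of Theorem \ref{hilbert}, the spectrum is almost surely purely singular continuous for
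\begin{enumerate}
\item i.i.d.\ potentials whose density is bounded by a constant less than $1$;
\item i.i.d.\ Cauchy potentials of any width $\lambda>0$;
\item $\lambda\tan\pi(\theta+n\alpha)$ and $\lambda\tan\pi(\theta+ny+n^2\alpha)$, for every $\lambda>0$ and every irrational $\alpha$.
\end{enumerate}
\end{cor}

Eigenvalues disappear when tunneling between two distant places is stronger than the difference of their energies. For nearest-neighbor hopping on $\Z$, Gordon's lemma \cite{G} turns this into a proof. Sharp thresholds were found for the almost Mathieu operator \cite{AYZ} and the Maryland model \cite{JL}. Jitomirskaya and Yang extended the absence of eigenvalues to singular potentials in general:

\begin{thm}[\cite{JY}]\label{JYthm}
Let $d=1$, let $T$ be the nearest-neighbor hopping, and let $V$ be meromorphic with real poles $\theta_1,\dots,\theta_m$. Let $q_n$ be the continued fraction denominators of $\alpha$, and $L$ the Lyapunov exponent. No $E$ with
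$$L(E)<\limsup_{n\to\infty}\frac1{q_n}\Big(\ln q_{n+1}+\sum_{j}\ln\|q_n(\theta-\theta_j)\|\Big)$$
is an eigenvalue.
\end{thm}

Later work covers potentials of semi-bounded variation \cite{JK2}, palindromic potentials \cite{Liu}, and sharp localization for monotone potentials \cite{JK1}. The proofs of absence of eigenvalues in this line use $2\times2$ transfer matrices. For $d\ge2$, Gordon and Nemirovski \cite{GN} need periodic approximations that are exponentially accurate in the volume of the period cell. For long-range hopping, recent results such as \cite{Cao,CSW} are on the side of localization.

The role of the exponent $d$ goes back to Anderson \cite{A}, whose argument for localization needs hopping that decays faster than $|n|^{-d}$. That half of the picture is a theorem:

\begin{thm}[\cite{AM}]\label{AMthm}
If $|T(n)|\le C|n|^{-s}$ with $s>d$, and the $V(n)$ are i.i.d.\ and uniform on $[-\lambda,\lambda]$ with $\lambda$ large, then $H$ almost surely has pure point spectrum.
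\end{thm}

Thus the exponent $d$ in Theorems \ref{main} and \ref{iid} is sharp. For the other half, Levitov \cite{Lev} argued by counting resonances that localization fails at $s=d$ however strong the disorder; see also \cite{MFDQS}. Some hypothesis on signs or boundedness is expected to be necessary, since the unbounded hopping $|n|^{-s}$ with $s<d$ is predicted to localize \cite{DKSS}. Aizenman and Warzel proved delocalization by resonances on trees \cite{AW1}. They also gave a criterion on general graphs that is conditional on tunneling estimates \cite{AW2}. We know of no earlier proof on $\Z^d$, for translation-invariant hopping and arbitrary disorder, of this half of the picture.

Theorem \ref{main} rests on a substitute for Gordon's lemma that uses no transfer matrices (Lemma \ref{gordon}). In Theorem \ref{iid}, tuning one site into resonance is the idea of \cite{AW1,AW2}. The new step is a lower bound on tunneling, obtained by subharmonicity in the energy. In Theorem \ref{hilbert}, $H$ is the Lax matrix of the Calogero--Moser system, and we use its classical rank-one commutator \cite{Mo}. Finite random versions of this matrix were studied in \cite{BGS}. The last step of that proof is a form of Guarneri's bound \cite{Gu}.

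We do not treat the unperturbed dipolar kernel for $d\ge2$. We do not decide whether the spectrum in Theorems \ref{main} and \ref{iid} is singular. Theorem \ref{main}(2) needs the signs, so it does not contain Theorem \ref{JYthm}.

\section{Preliminaries: covariant operators, Green's function}

The standard facts in this section can be found in \cite{AWbook}. Let $(S^ku)_n=u_{n-k}$ and $(X_ju)_n=n_ju_n$. A family $A_\omega$ is \emph{covariant} if $A_{\tau_k\omega}=S^{-k}A_\omega S^k$. On uniformly bounded covariant families, $\cT(A)=\E\langle\delta_0,A\delta_0\rangle$ is a trace. Hence $\|A\|_2^2=\E\|A\delta_0\|^2$ satisfies
$$\|BAC\|_2\le\|B\|\,\|A\|_2\,\|C\| .$$
The density of states measure is $\E\mu_0$. We use the \emph{rank inequality}: adding a covariant self-adjoint operator whose range projection has trace $u$ changes the distribution function of this measure by at most $u$.

In the next lemma the random parameter may include $\xi$, on which $\tau$ acts trivially.

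\begin{lemma}\label{select}
Suppose that $H$ has an eigenvalue with positive probability. Then there are an event $A$ of probability $p>0$, a number $M$, a compact set $\cK$ of unit vectors with diameter at most $1/4$, and measurable maps $E:A\to[-M,M]$ and $\psi:A\to\cK$ such that $H\psi=E\psi$ and $\|T\|\le M$ on $A$.
\end{lemma}

\begin{proof}
The eigenvalue equation is a Borel condition, so the measurable selection theorem provides a normalized eigenpair. The distribution of $\psi$ is tight and charges some ball of radius $1/8$. It remains to shrink the event.
\end{proof}

Call a site $n$ \emph{marked} if $\tau_n\omega\in A$. Then $E_n=E(\tau_n\omega)$ and $\psi_n=S^n\psi(\tau_n\omega)$ form an eigenpair of $H_\omega$. By compactness,
\begin{equation}\label{compact}
\lim_{L\to\infty}\sup_{\psi\in\cK}\|\one_{|n|>L}\psi\|=0,\qquad
\lim_{|k|\to\infty}\sup_{\psi,\psi'\in\cK}|\langle\psi',S^k\psi\rangle|=0 .
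\end{equation}

For $z=E+i\eta$ with $\eta>0$, let $G=(H-z)^{-1}$ and $G(m,n)=G(m,n;z)=\langle\delta_m,G\delta_n\rangle$. Then
\begin{equation}\label{ward}
\eta\|G\delta_n\|^2=\eta\|G^*\delta_n\|^2=\im G(n,n),
\end{equation}
and Kolmogorov's inequality gives, uniformly in $\eta$,
\begin{equation}\label{kolm}
|\{E:|G(n,n;E+i\eta)|>L\}|\le C/L .
\end{equation}
Define $\Sigma_n,\varphi_n,t_n$ by
\begin{equation}\label{rankone}
G(n,n)=\frac1{V(n)-\Sigma_n},\qquad\varphi_n=\frac{G\delta_n}{G(n,n)},\qquad t_n=\frac{G(n,0)}{G(n,n)} .
\end{equation}
None of the three depends on $V(n)$, and $\|\varphi_n\|^2=\im\Sigma_n/\eta$. If only $V(n)$ is changed, the new resolvent $\tilde G$ satisfies
\begin{equation}\label{change}
\tilde G\delta_0=G\delta_0+\big(\tilde G(n,0)-G(n,0)\big)\varphi_n .
\end{equation}
Finally, spectral averaging says that $\int\mu_0(B)\,dV(0)=|B|$ for every Borel set $B$.

\section{Absence of point spectrum}

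The following lemma replaces Gordon's lemma. It is proved in Section \ref{secgordon}.

\begin{lemma}\label{gordon}
Let the hopping be \eqref{signs}, and let $A$ be as in Lemma \ref{select}. For $K\ge1$, let $A_k(K)$ be the event that $0$ and $k$ are marked and $|E_0-E_k|\le Kc_k$. Then
$$\sum_{k:\,c_k>0}\PP(A_k(K))<\infty .$$
\end{lemma}

\subsection{Proof of Theorem \ref{main}}
Suppose that there are eigenvalues with positive probability, and apply Lemma \ref{select}.

(1) Fix $K'$, and cut $[-M,M]$ into $q\le3MN^d/K'$ intervals of length at most $K'N^{-d}$. Let $m$ be the number of marked sites in $[1,N]^d$, so that $\E m=pN^d$. At least $m^2/q$ ordered pairs of these sites have their energies in a common interval. Taking expectations and using stationarity,
$$\sum_{|k|<N}\PP\big(0,k\text{ marked},\ |E_0-E_k|\le K'N^{-d}\big)\ge\frac{p^2K'}{3M}.$$
For all but finitely many $k$ we have $c_k\ge c|k|^{-d}$, so the $k$-th term is at most $\PP(A_k(K'/c))$. By Lemma \ref{gordon} and dominated convergence, the left side tends, as $N\to\infty$, to
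$$\sum_k\PP(0,k\text{ marked},\ E_0=E_k)<\infty .$$
This limit does not depend on $K'$, which is impossible for large $K'$.

(2) Since $|f|+|g|\ge c$, the function $v=g/f$ satisfies
$$|v(x)-v(x')|\le C\|x-x'\|(1+|v(x)|)(1+|v(x')|).$$
Let $(\xi,\theta)$ and $(\xi,\theta')$ lie in $A$, with eigenpairs $(E,\psi)$ and $(E',\psi')$. Then $\|V_\theta\psi\|\le2M$ and $\|V_{\theta'}\psi'\|\le2M$. Also $|\langle\psi',\psi\rangle|\ge1/2$ and
$$(E-E')\langle\psi',\psi\rangle=\langle\psi',(V_\theta-V_{\theta'})\psi\rangle .$$
Hence $|E-E'|\le C\|\theta-\theta'\|$.

Take a sequence of $k$ with $\|k\cdot\alpha\|\le Cc_k$. The kernels are square summable, so $c_k\to0$ and $\|k\cdot\alpha\|\to0$. For a suitable $K$, the event $A_k(K)$ is then simply the event that $0$ and $k$ are marked. Its probability tends to $p$, by continuity of translations in $L^1$. This contradicts Lemma \ref{gordon}. \qed

\subsection{Proof of Theorem \ref{iid}}\label{seciid}
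It is enough to prove \eqref{packing} for $\kappa=1-a$ with a fixed $a\in(s/d,1)$. The last assertion of the theorem then follows from stationarity and \cite[Proposition 2.2]{F}.

Let $\nu$ be the law of $V(0)$. For $M\ge1$, let $\mathcal S_M$ be the set of $x$ with $\nu([x+r,x+2r])\ge r/M$ for all $0<r\le1/M$. These sets increase with $M$ and cover $\nu$-a.e.\ point. Put
\begin{equation}\label{good}
\cE_n=\big\{E\in[-M,M]:\ \exists x\in\mathcal S_M\ \ \forall\eta\in(0,1]\ \ |\Sigma_n(E+i\eta)-x|\le M\eta^a\big\}.
\end{equation}
If the $\liminf$ in \eqref{packing} is positive at $E$, then $\im G(0,0;E+i\eta)\ge c\eta^{-a}$ for $\eta\le1$. Thus $|V(0)-\Sigma_0|\le C\eta^a$, and $E\in\cE_0$ for large $M$. The set $\cE_0$ does not depend on $V(0)$. By spectral averaging, it suffices to show that $|\cE_0|=0$ almost surely, for each $M$.

Suppose not. Fix $s<\sigma'<\sigma<da$, and a small $\delta>0$ depending only on $\sigma,\sigma',d$. By the Lebesgue density theorem there is an interval $J$ with rational endpoints such that
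$$p:=\PP\big(|J\cap\cE_0|\ge(1-\delta)|J|\big)>0 .$$
Let $E_J$ be the center of $J$, and let $D$ be the closed disc with center $E_J+i\sqrt\delta|J|$ and radius $\sqrt\delta|J|/2$.

By \eqref{size} there are $c,K>0$ and arbitrarily large $N$ for which
$$\cN=\{n:N\le|n|\le KN,\ |T(n)|\ge cN^{-s}\}$$
has at least $cN^d$ points. Let $\eta=N^{-d}$, and choose $n$ uniformly from $\cN$, independently of $V$. We consider four events.

(i) \emph{$|J\cap\cE_0\cap\cE_n|\ge(1-2\delta)|J|$.} By mixing, this has probability at least $p^2-o(1)$.

(ii) \emph{$|G(n,0;E+i\eta)|\le N^{-\sigma}$ for $E\in\cE_0\cap\cE_n$ outside a set of measure $\delta|J|$.} By Lemma \ref{tune}, this has probability $1-o(1)$.

(iii) \emph{$|G(n,0;iy)|\ge cN^{-s}/(4y^2)$.} If $|V(0)|,|V(n)|\le y$, then the first-order term in Lemma \ref{complex}(2) has modulus at least $cN^{-s}/(2y^2)$. The remainder exceeds half of this with probability at most $Cy^{-2}$. We fix $y$ so large that $iy\notin D$ and (iii) has probability at least $1-p^2/2$.

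Let $\mathcal O$ be an open disc that contains $D$ and $iy$ and is relatively compact in the upper half-plane $\C_+$. Let $h>0$ be the harmonic measure of $\partial D$ in $\mathcal O\setminus D$, seen from $iy$. Fix $\eps>0$ with $\sigma'h+(s-\eps)(1-h)>s$.

(iv) \emph{$|G(n,0;z)|\le N^{-s+\eps}$ on $\mathcal O$.} By Lemma \ref{complex}(1) and the mean value inequality, $\E\sup_{\mathcal O}|G(n,0;z)|^2\le CN^{-2s+\eps}$. So (iv) has probability $1-o(1)$.

For large $N$ all four events occur for some $(V,n)$. In the half-plane $\im z\ge\eta$ we have $|G(n,0;z)|\le N^d$. By (i) and (ii), $|G(n,0;z)|\le N^{-\sigma}$ on a subset of $J+i\eta$ of measure at least $(1-3\delta)|J|$. Seen from any point of $D$, this subset has harmonic measure at least $1-C\sqrt\delta$. For small $\delta$, the two-constants theorem therefore gives $|G(n,0;z)|\le N^{-\sigma'}$ on $D$. A second application, in $\mathcal O\setminus D$ and with (iv), gives
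$$|G(n,0;iy)|\le N^{-\sigma'h-(s-\eps)(1-h)} .$$
This contradicts (iii). \qed

\subsection{Proof of Theorem \ref{hilbert}}
For $w\notin\R$, let $R=(X-w)^{-1}$ and $R(n)=(n-w)^{-1}$. The matrix of $2\pi i[R,H]$ is $-R(m)R(n)$ off the diagonal and $0$ on it. Hence
\begin{equation}\label{CM}
R^2-2\pi i[R,H]\quad\text{has rank one.}
\end{equation}

(1) Suppose there are eigenvalues, and apply Lemma \ref{select}. By \eqref{compact} there is $L$ such that $|\langle\psi_m,\psi_n\rangle|\le1/2$ whenever $|m-n|\ge L$. For typical $\omega$ and large $N$, the interval $[0,N]$ contains at least $pN/(2L)$ marked sites at mutual distances at least $L$. Two of them, $m$ and $n$, satisfy $|E_m-E_n|\le K/N$, with $K$ independent of $N$.

Take $w=iN$. By \eqref{CM}, the matrix
$$Y_{jl}=N^2\langle\psi_j,R^2\psi_l\rangle-2\pi iN^2(E_l-E_j)\langle\psi_j,R\psi_l\rangle,\qquad j,l\in\{m,n\},$$
has zero determinant. By \eqref{compact}, $\|(R-R(j))\psi_j\|=o(1/N)$, and the same holds for the adjoint. Moreover $(E_l-E_j)\langle\psi_j,\psi_l\rangle=0$. Therefore
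$$Y_{jl}=N^2R(j)R(l)\langle\psi_j,\psi_l\rangle+o(1).$$
Since $N|R(j)|\ge2^{-1/2}$, we get $|\det Y|\ge\frac3{16}-o(1)$, a contradiction.

(2) The symbol of $T$ is $\frac12-x$ for $0<x<1$. So for $0<u<1$,
\begin{equation}\label{gauge}
e^{2\pi iuX}He^{-2\pi iuX}=H-u+P_u,
\end{equation}
where $P_u$ is a translation-invariant projection with $\cT(P_u)=u$. The left side has the same density of states as $H$. By the rank inequality, every interval of length $u$ has mass at most $u$. Thus $\rho$ exists and $\rho\le1$.

Let $\rho_n(E)$ be the density of the absolutely continuous part of $\mu_n$, and let $\bar\rho(E)=\E\rho_0(E)$. Then $\bar\rho\le\rho$ a.e. In Section \ref{secac} we prove:

\begin{lemma}\label{ac}
For a.e.\ $(\omega,E)$ with $\rho_0(E)>0$, we have $\bar\rho(E)\ge1$.
\end{lemma}

Thus almost surely every $\rho_n$ vanishes a.e.\ on $\{\rho<1\}$. Together with (1), this proves (2). \qed

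\begin{proof}[Proof of Corollary \ref{cor}]
In case (1), $\rho<1$ by Wegner's estimate. In cases (2) and (3), the averaged resolvent is $(T-i\lambda-z)^{-1}$. This is Lloyd's formula; for the tangent it follows from the mean value property in $e^{-2\pi i\theta}$, as in \cite{S}. Hence
$$\rho(E)=\frac1\pi\int_{-1/2}^{1/2}\frac{\lambda\,dx}{(E-x)^2+\lambda^2}<1. \qedhere$$
\end{proof}

\section{Key lemmas}

In this section we work under the hypotheses of Theorem \ref{iid}. The first lemma says that at complex energies the Green's function is of the size of the hopping.

\begin{lemma}\label{complex}
\begin{enumerate}
\item For every $\eps>0$, locally uniformly in $z\in\C_+$,
$$\E\sum_{|n|\ge N}|G(n,0;z)|^2\le CN^{d-2s+\eps}.$$
\item Let $g_n=(V(n)-iy)^{-1}$. For large $y$, with $C$ independent of $y$ and $N\ge1$,
$$\E\sum_{|n|\ge N}|G(n,0;iy)+g_nT(n)g_0|^2\le Cy^{-6}N^{d-2s}.$$
\end{enumerate}
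\end{lemma}

\begin{proof}
Fix a real even $\chi\in C_c^\infty((-1,1)^d)$ equal to $1$ near $0$, and let $T_r(n)=\chi(n/r)T(n)$. Multiplying the kernel by a function $F(n/r)$ increases the operator norm by a factor of at most $\|\hat F\|_{L^1}$. Together with \eqref{size}, this gives
$$\|T_r\|\le C,\qquad\|T-T_r\|_2\le Cr^{d/2-s},$$
and $\|e^{bX_j}T_re^{-bX_j}-T_r\|\le C|b|r$ for $|b|r\le1$.

(1) Let $G_r=(T_r+V-z)^{-1}$. By the Combes--Thomas argument, $\|\one_{|n|\ge N}G_r\delta_0\|\le Ce^{-cN/r}$. By the resolvent identity, $\|G-G_r\|_2\le Cr^{d/2-s}$. Take $r=N^{1-\eps'}$ with $\eps'$ small.

(2) Let $g=(V-iy)^{-1}$, and expand $G=\sum_{m\ge0}(-1)^mg(Tg)^m$. At $n\ne0$, the terms with $m\le1$ contribute $-g_nT(n)g_0$. For $m\ge2$ take $r=N/m$. Then $g(T_rg)^m\delta_0$ is supported in $|n|<N$, and telescoping gives
$$\|g(Tg)^m-g(T_rg)^m\|_2\le mC^my^{-m-1}(N/m)^{d/2-s}.$$
The sum over $m\ge2$ is at most $Cy^{-3}N^{d/2-s}$.
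\end{proof}

The second lemma says that on the sets \eqref{good} it has to be much smaller.

\begin{lemma}\label{tune}
Let $0<\sigma<da$, $K>1$ and $\eta=N^{-d}$. Then, as $N\to\infty$,
$$\sum_{0<|n|\le KN}\E\,\big|\{E\in\cE_0\cap\cE_n:|G(n,0;E+i\eta)|>N^{-\sigma}\}\big|=o(N^d).$$
\end{lemma}

\begin{proof}
Choose $\eps>0$ with $\sigma+3\eps<da$, and put
$$L=N^\eps,\qquad\Gamma=M\eta^{a-1}=MN^{d-da},\qquad r_0=N^{-\sigma}/L .$$
For large $N$ we have $M\eta^a\le r_0/2$. By \eqref{kolm} we may discard the energies at which $|G(0,0)|>L$ or $|G(n,n)|>L$. Fix $E\in[-M,M]$, and let $F_n$ be the event
$$E\in\cE_0\cap\cE_n,\quad|G(0,0)|\le L,\quad|G(n,n)|\le L,\quad|G(n,0)|>N^{-\sigma}.$$
It suffices to show that $\sum_{n\ne0}\PP(F_n)=o(N^d)$ uniformly in $E$. On $F_n$,
$$\|G\delta_0\|\le L\sqrt\Gamma,\qquad\|\varphi_n\|\le\sqrt\Gamma,\qquad|t_n|\ge r_0 .$$

First consider $|t_n|>1/M$. By stationarity and \eqref{ward},
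$$\sum_n\PP(E\in\cE_n,\ |t_n|>1/M)\le M^2\,\E\Big[\one_{E\in\cE_0}\sum_m\frac{|G(0,m)|^2}{|G(0,0)|^2}\Big]\le M^2\Gamma .$$

Now take a configuration in $F_n$ with $r:=|t_n|\le1/M$. Let $x\in\mathcal S_M$ be the point in the definition of $\cE_n$. Replace $V(n)$ by any $v\in[x+r,x+2r]$; these $v$ have $\nu$-measure at least $r_0/M$. Then $r/2\le|v-\Sigma_n|\le3r$, and so $1/3\le|\tilde G(n,0)|\le2$ by \eqref{rankone}. Since $|G(n,0)|\le L$, formula \eqref{change} shows that the new configuration lies in the event
$$F_n'=\{|G(n,0)|\ge1/3,\ \|G\delta_0\|\le4L\sqrt\Gamma\}.$$
By Fubini's theorem, $\PP(F_n,\ |t_n|\le1/M)\le Mr_0^{-1}\PP(F_n')$. No configuration lies in more than $144L^2\Gamma$ of the events $F_n'$. Hence
$$\sum_{n\ne0}\PP(F_n)\le CL^3N^\sigma\Gamma=CN^{d+\sigma+3\eps-da}=o(N^d). \qedhere$$
\end{proof}

\section{Proof of Lemma \ref{gordon}}\label{secgordon}

We show that changing one sign turns a resonant pair into a wave that first reaches the site $k$ at a time of order $1/c_k$. A given operator can do this for only boundedly many $k$.

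Put $\kappa=\min(1/K,1/32)$ and $\eps=\kappa/20$. Choose a finite $\eps$-net $\mathcal F\subset\cK$, and a finite set $\Lambda$ such that $\|\one_{\Lambda^c}\psi\|\le\eps$ for all $\psi\in\cK$. For $c_k>0$, let $s_k$ be the integer power of $2$ with
$$\kappa/2<s_kc_k\le\kappa .$$
We may assume that $|k|$ is large. In particular $\Lambda+k\subset\Lambda^c$.

Let $(\xi,\omega)\in A_k(K)$, and let $\xi'$ be obtained from $\xi$ by changing the sign $\xi_{\pm k}$. The corresponding operator is $H'=H+W$, where
$$W=\mp2c_k(S^k+S^{-k}),\qquad\|W\|\le4c_k .$$
Duhamel's formula, iterated once, gives for $t\ge0$
\begin{align*}
\langle\psi_k,e^{-itH'}\psi_0\rangle={}&e^{-itE_0}\langle\psi_k,\psi_0\rangle\\
&-i\langle\psi_k,W\psi_0\rangle\int_0^te^{-i(t-t')E_k-it'E_0}\,dt'+\mathcal R,\qquad|\mathcal R|\le8c_k^2t^2 .
\end{align*}
Both $S^{-k}\psi_k$ and $\psi_0$ lie in $\cK$, so $|\langle\psi_k,S^k\psi_0\rangle|\ge31/32$. By \eqref{compact}, $\langle\psi_k,\psi_0\rangle$ and $\langle\psi_k,S^{-k}\psi_0\rangle$ tend to $0$ uniformly as $|k|\to\infty$. Thus $|\langle\psi_k,W\psi_0\rangle|\ge1.9c_k$.

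Take $t=s_k$. Then $t|E_0-E_k|\le1$, so the integral has modulus at least $0.95t$. Also $|\mathcal R|\le c_kt/4$. Hence, for large $|k|$,
$$|\langle\psi_k,e^{-is_kH'}\psi_0\rangle|\ge1.5\,c_ks_k-o(1)\ge\kappa/2=10\eps .$$
Choose $\phi\in\mathcal F$ with $\|\phi-\psi_0\|\le\eps$. We obtain
\begin{equation}\label{leak}
\|\one_{\Lambda+k}\,e^{-is_kH'}\phi\|\ge8\eps .
\end{equation}
On the other hand, $\|e^{-itH'}\psi_0-e^{-itE_0}\psi_0\|\le4c_kt\le\eps$ for $0\le t\le s_k/80$. Therefore
\begin{equation}\label{noleak}
\|\one_{\Lambda^c}\,e^{-itH'}\phi\|\le3\eps\qquad\text{for }0\le t\le s_k/80 .
\end{equation}

Let $A'_{k,\phi}$ be the set of $(\xi',\omega)$ whose operator satisfies \eqref{leak} and \eqref{noleak}. The change of sign preserves the measure, so
$$\PP(A_k(K))\le\sum_{\phi\in\mathcal F}\PP(A'_{k,\phi}).$$

Fix $\phi$ and $(\xi',\omega)$. Suppose that this point lies in both $A'_{k,\phi}$ and $A'_{l,\phi}$. Then \eqref{leak} for $l$ and \eqref{noleak} for $k$ force $s_l>s_k/80$, and the same holds with $k$ and $l$ exchanged. So the times $s_k$ of all such $k$ take at most $7$ values. For each value $t$,
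$$\sum_k\|\one_{\Lambda+k}\,e^{-itH'}\phi\|^2=\#\Lambda,$$
so \eqref{leak} holds for at most $\#\Lambda/(8\eps)^2$ of them. Integrating, we find that the sum of $\PP(A_k(K))$ over large $|k|$ is at most $7\,\#\mathcal F\,\#\Lambda/(8\eps)^2$. \qed

\section{Proof of Lemma \ref{ac}}\label{secac}

The idea is that \eqref{CM} forces absolutely continuous states to travel at one fixed speed, and this speed determines their density.

\subsection{Two consequences of the commutator}
By \eqref{CM}, the operator $GR^2G+2\pi i[R,G]$ has rank one. Multiply it by $w^2$ and let $w\to i\infty$. It follows that the matrix
$$B(m,n;z)=\partial_zG(m,n)-2\pi i(m-n)G(m,n)$$
has rank at most one. In particular,
\begin{equation}\label{minor}
B(m,0)B(0,n)=\partial_zG(0,0)\,B(m,n).
\end{equation}

Next, $|\cT(P_uY)|\le u$ for every covariant unitary $Y$. By \eqref{gauge} and Duhamel's formula,
\begin{align*}
\E\sum_n|e^{2\pi iun}-1|^2|\langle\delta_n,e^{-itH}\delta_0\rangle|^2
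&=2\operatorname{Re}\cT\big(1-e^{itH}e^{-it(H-u+P_u)}\big)\\
&\le4|t|u .
\end{align*}
Averaging over $u\in(0,1/L)$, we see that the expected mass of $e^{-itH}\delta_0$ in $\{|n|\ge L\}$ is at most $C|t|/L$. Hence $\E\sum_n|n|^{1/2}|\langle\delta_n,e^{-itH}\delta_0\rangle|^2\le C|t|^{1/2}$. At $z=E+i\eta$, define
$$Q_\eta(E)=\eta\sum_n\Big[|\eta n|^{1/2}\big(|G(n,0)|^2+|G(0,n)|^2\big)+\frac{\im G(n,n)}{1+\eta^2n^2}\Big].$$
Plancherel's theorem in $t$ and $\int\im G(n,n)\,dE=\pi$ give
\begin{equation}\label{Q}
\E\int Q_\eta(E)\,dE\le C,\qquad0<\eta\le1 .
\end{equation}

\subsection{Choice of the energy}
By the ergodic theorem, for a.e.\ $\omega$ the averages $N^{-1}\sum_{n=0}^{N-1}\rho_{\pm n}(E)$ tend to $\bar\rho(E)$ for a.e.\ $E$. Fix such an $\omega$. By Egorov's theorem, $\{\rho_0>0\}$ is covered, up to a null set, by countably many bounded Borel sets $\cE$ on which this convergence is uniform and $\mu_0$ is absolutely continuous.

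Take $E_*\in\cE$ and put $\varrho=\rho_0(E_*)>0$. Excluding a null set of $(\omega,E_*)$, we may assume the following.
\begin{itemize}
\item $E_*$ is a density point of $\cE$ and a Lebesgue point of $\one_\cE\rho_0\bar\rho$.
\item $|\mu_0-\varrho\,dE|([E_*-r,E_*+r])=o(r)$ as $r\to0$.
\item $Q_\eta(E_*)\le C_*$ along some sequence $\eta\to0$. This follows from \eqref{Q} and Fatou's lemma.
\end{itemize}
All limits below are taken along this sequence.

Write $z=E_*+\eta\zeta$ with $\zeta\in\C_+$, and let $g_n(\zeta)=\sqrt\eta\,G(n,0;z)$. Locally uniformly in $\zeta$ we have $\im G(0,0)\to\pi\varrho$, and therefore
\begin{equation}\label{flat}
\eta\,\partial_zG(0,0)\to0,\qquad\|g(\zeta)\|^2\to\pi\varrho/\im\zeta .
\end{equation}

\subsection{The speed}
Fix $K\ge1$ and let $\Lambda=\{|n|\le K/\eta\}$. Put
$$b_+(\zeta)=\eta^{3/2}\|B(\cdot,0)\|_{\ell^2(\Lambda)},\qquad b_-(\zeta)=\eta^{3/2}\|B(0,\cdot)\|_{\ell^2(\Lambda)} .$$
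For $n\in\Lambda$ and $\zeta$ in a compact set, \eqref{ward} and $\partial_zG=G^2$ show that the $n$-th row and column of $B$ have squared $\ell^2(\Lambda)$ norm at most $C\eta^{-3}\im G(n,n)$. So $b_\pm$ are locally bounded. By Harnack's inequality and the bound on $Q_\eta(E_*)$, also $\|B\|_{\ell^2(\Lambda\times\Lambda)}\le C\eta^{-2}$. Now \eqref{minor} and \eqref{flat} give $b_+b_-\to0$ locally uniformly.

The functions $\ln b_\pm$ are subharmonic and locally bounded above. A sequence of such functions either tends to $-\infty$ locally uniformly or has a subsequence that converges in $L^1_{\rm loc}$. So, along a subsequence, one of $b_\pm$ tends to $0$ locally uniformly. We treat $b_+$. For $b_-$, replace $G(n,0)$ by $G(0,-n)$ in what follows.

We have $\partial_\zeta g_n-2\pi i\eta n\,g_n=\eta^{3/2}B(n,0)$. Integrating,
\begin{equation}\label{ode}
g_n(\zeta)=e^{2\pi i\eta n(\zeta-i)}g_n(i)+o(1)\quad\text{in }\ell^2(\Lambda),
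\end{equation}
locally uniformly in $\zeta$. Take $\zeta=iy$ with $y>1$. For $n<0$ the exponential has modulus at least $1$, so by \eqref{flat}
$$\limsup\sum_{n\in\Lambda,\,n<0}|g_n(i)|^2\le\pi\varrho/y .$$
As $y$ is arbitrary, this sum tends to $0$. Also $\sum_{n\notin\Lambda}|g_n(i)|^2\le C_*K^{-1/2}$.

Fix $0<\eps<1$ and put $w_n=e^{-4\pi(1-\eps)\eta n}$. Applying \eqref{ode} at $\zeta=x+i\eps$, we conclude that
\begin{equation}\label{lower}
\sum_{n\ge0}w_n|g_n(x+i\eps)|^2\ge\pi\varrho-C_*K^{-1/2}-o(1),
\end{equation}
locally uniformly in $x\in\R$.

\subsection{The density}
Fix $L$, let $I=\cE\cap[E_*-L\eta,E_*+L\eta]$, and put
$$h_n(\zeta)=\sqrt\eta\,\langle\delta_n,G(z)\one_I(H)\delta_0\rangle .$$
By the choice of $E_*$,
$$\|g(\zeta)-h(\zeta)\|^2=\eta\int_{I^c}\frac{d\mu_0(E)}{|E-z|^2}\to\varrho\int_{|x'|>L}\frac{dx'}{|x'-\zeta|^2}.$$
The average of this limit over $\zeta\in[-L,L]+i\eps$ tends to $0$ as $L\to\infty$.

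The function $h_n/\sqrt\eta$ is the Cauchy transform of a density whose squared modulus is at most $\one_I\rho_0\rho_n$. By Plancherel's theorem,
$$\int_\R|h_n(x+i\eps)|^2\,dx\le4\pi^2\int_I\rho_0\rho_n\,dE .$$
Summation by parts gives $4\pi(1-\eps)\eta\sum_{n\ge0}w_n\rho_n(E)\to\bar\rho(E)$, uniformly on $\cE$. Therefore
$$\frac1{2L}\int_{-L}^L\sum_{n\ge0}w_n|h_n(x+i\eps)|^2\,dx\le\frac{\pi\varrho\,\bar\rho(E_*)}{1-\eps}+o(1).$$
Average \eqref{lower} over $x\in[-L,L]$, and use the triangle inequality and $w_n\le1$. Letting $\eta\to0$ and then $L\to\infty$, we get
$$\pi\varrho-C_*K^{-1/2}\le\frac{\pi\varrho\,\bar\rho(E_*)}{1-\eps}.$$
Since $\eps$ and $K$ are arbitrary, $\bar\rho(E_*)\ge1$. \qed

\end{document}
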